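\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Rop}{\mathcal{R}}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{The Insider Effect: Adverse Selection, Market Share, and the Efficiency of Large Double Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a large double auction must be efficient once it generates any trade at all. With private values, Cripps and Swinkels (2006) proved that it must. With interdependent values, Reny and Perry (2006) proved that some equilibrium approximates the fully revealing rational expectations equilibrium. We determine whether the other equilibria of their model do so as well.

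For symmetric equilibria the answer is yes, with no assumption of monotonicity, pure strategies, or a minimal amount of trade. More generally, a sequence of equilibria with trade is asymptotically efficient if and only if the largest trader's market share vanishes. In that case the price reveals the state.

The condition on market shares cannot be dropped. For every interior pricing rule we construct an open set of environments in which the same four traders carry out all trade, however large the market, while everyone else strictly prefers to stay out. The Cripps--Swinkels theorem therefore fails under interdependent values, and it fails only through the presence of such insiders.
\end{abstract}
\newpage

Many stock exchanges open and close the day with a double auction. Buyers submit bids, sellers submit asks, and one price clears the market. The traders differ in their need for the asset, and each knows something about its quality. We expect such a market to move the asset to those who value it most and to produce a price that summarizes what the traders know.

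Size alone cannot guarantee this. If all sellers ask too much and all buyers bid too little, no single trader can create a trade. With private values, however, this is the only way a large market can fail. \citet{CS} showed that every \emph{nontrivial} equilibrium, meaning one with a positive probability of trade, is nearly efficient. Intuitively, a little trade attracts those who have the most to gain, and their orders attract further orders.

With interdependent values this logic meets an obstacle. Consider a buyer who contemplates entering a market that has a few regular participants. Her order is executed only if it gets past theirs. She therefore buys when the regular buyers have seen no reason to, and she pays more when they have. The regulars act as a screen, and what passes through it is adversely selected. Can this keep a large market thin? If it can, what separates the equilibria that work from those that do not?

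We answer both questions in the model of \citet{RP}, the standard strategic foundation for rational expectations. (1) Every nontrivial equilibrium in which no trader has a large market share is close to the fully revealing rational expectations equilibrium. This covers mixed and non-monotone strategies, continuous bids, and fine price grids. (2) In particular, every nontrivial symmetric equilibrium of a large market is nearly efficient. (3) In an open set of environments, four insiders can keep any number of identical competitors out, and the realized fraction of the gains from trade tends to zero.

\medskip\noindent\textbf{Organization:} Section~\ref{sec:rel} reviews related work. Section~\ref{sec:model} contains the model, the convergence theorem, and a lemma used throughout. We prove the convergence theorem in Section~\ref{sec:conv} and construct the insider equilibria in Section~\ref{sec:ins}. Section~\ref{sec:ex} gives an example, and Section~\ref{sec:conc} concludes.

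\section{Related work}\label{sec:rel}

The convergence of double auctions is well understood when values are private. \citet{RSW} bounded the inefficiency of symmetric equilibria with independent values. \citet{CS} allowed asymmetry and correlation, and proved that all nontrivial equilibria are asymptotically efficient. \citet{JS} and \citet{FMS} established the existence of equilibria with trade. Our question is that of Cripps and Swinkels. Our setting differs in that the event of trading carries information about a trader's own value.

For interdependent values, \citet{RP} showed that, generically, a large auction on a sufficiently fine grid has a monotone equilibrium near the fully revealing one. \citet{BG} shortened the proof and removed two assumptions. These theorems produce one good equilibrium and leave the others unrestricted. \citet{BGW} study limit economies with several types of traders. \citet{SWZ} analyze a class of simple equilibria by a combination of theorems and numerical experiments, and \citet{KY} obtain asymptotic efficiency from a different mechanism. To the best of our knowledge, it was not known whether all nontrivial equilibria of the Reny--Perry model converge, even among the symmetric ones.

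Our results also relate to one-sided auctions with common values. \citet{PS} proved information aggregation for the symmetric equilibrium, and we adapt their idea that the winner's curse makes it profitable to outbid a tie. \citet{Mil} showed that second-price auctions also have asymmetric equilibria, in which aggressive bidding by one bidder makes another cautious. In those auctions the supply is sold in any case. Here the volume is endogenous, and the insiders' bids move the price on both sides of the market.

Finally, we borrow three techniques. The capping argument in Lemma~\ref{lem:cap} is in the spirit of \citet{KR} and \citet{Leh}. Proposition~\ref{prop:thick}, which treats markets that are already thick, combines a bound on price impact, as in \citet{CS}, with the method of summing the payoffs of fixed deviations, as in \citet{FILRS}. The description of equilibria by a pair of differential equations goes back to \citet{ChS} and \citet{SW}. Our main contributions concern thin markets, in Proposition~\ref{prop:thin} and Theorem~\ref{thm:ins}.

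\section{The Model}\label{sec:model}

There are $n$ traders. Of these, $m\ge2$ are sellers with one unit each, and $n-m\ge 2$ are buyers with unit demand. Let $\alpha=m/n$. A state $\omega\in[0,1]$ is drawn from a continuous positive density $g$. Given $\omega$, the traders receive independent signals $x_i\in[0,1]$ with density $f(\cdot|\omega)$ and distribution function $F(\cdot|\omega)$. Trader $i$ values a unit at $v(x_i,\omega)$.

\begin{definition}
The pair $(f,v)$ is an \emph{environment} if $f$ and $v$ are $C^2$ on $[0,1]^2$ and
\[
f>0,\qquad \partial_x\partial_\omega\log f>0,\qquad v_x>0,\qquad v_\omega\ge0 .
\]
\end{definition}

The second condition is the strict monotone likelihood ratio property (MLRP). The score $\partial_\omega\log f(x|\omega)$ has mean zero and increases in $x$. Hence $f(x|\cdot)$ is strictly increasing for $x$ near $1$ and strictly decreasing for $x$ near $0$.

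Let $I$ be a compact interval containing the range of $v$. Bids, a term that includes asks, lie in a set $\B$. This is either $I$ itself or a finite grid in $I$ that contains both endpoints. The \emph{tick size} $h$ is the largest gap in the grid, and $h=0$ means $\B=I$. Traders are ranked by their bids $b_{(1)}\ge\dots\ge b_{(n)}$, and ties are broken by independent uniform priority numbers. The top $m$ traders are the \emph{holders}. A buyer trades if she is a holder, and a seller trades if he is not. For a fixed $k\in[0,1]$, all trades take place at the price
\[
P=k\,b_{(m)}+(1-k)\,b_{(m+1)} .
\]
A trading buyer earns $v(x_i,\omega)-P$, a trading seller earns $P-v(x_i,\omega)$, and the rest earn zero. We consider all Bayes--Nash equilibria in behavioral strategies.

Let $\pi_i$ be the probability that $i$ trades. Let $V$ be the expected number of units traded, so the $\pi_i$ sum to $V$ on each side. Let $G$ be the expected gains from trade, which equal the sum of expected payoffs, and let $G^{FB}$ be their first-best level.

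\begin{definition}
An equilibrium is \emph{nontrivial} if $V>0$. Its \emph{largest market share} is $\rho=\max_i\pi_i/V$. It is \emph{symmetric} if all buyers use one strategy and all sellers use one strategy.
\end{definition}

Define $x^*(\omega)$ by $1-F(x^*(\omega)|\omega)=\alpha$. The fully revealing rational expectations price is $p^*(\omega)=v(x^*(\omega),\omega)$, which is strictly increasing in $\omega$.

\subsection{Analysis and Results}

Our first question is when a little trade implies nearly efficient trade. The answer is that it does so whenever the trade is dispersed.

\begin{theorem}\label{thm:conv}
Fix $g$, an environment, $I$, $k\in[0,1]$ and $\alpha_0\in(0,\frac12)$. There are $c,C>0$ such that, whenever $\alpha\in[\alpha_0,1-\alpha_0]$ and $h\le c$, every nontrivial equilibrium with $\rho\le c$ satisfies
\[
V\ge cn\qquad\text{and}\qquad 1-\frac{G}{G^{FB}}+\E\big(P-p^*(\omega)\big)^2\le C\big(n^{-1/2}+h\big).
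\]
\end{theorem}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They do not depend on the market size, the grid, or the equilibrium. We write $A\asymp B$ if $cB\le A\le CB$.

\begin{corollary}\label{cor}
Take any sequence of nontrivial equilibria with $n\to\infty$, $h\to0$ and $\alpha\in[\alpha_0,1-\alpha_0]$. The following are equivalent: (a) $\rho\to0$; (b) $V\to\infty$; (c) $G/G^{FB}\to1$. They imply that $P-p^*(\omega)\to0$ in mean square, and they hold whenever the equilibria are symmetric.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:conv}, (a) implies (c) and the convergence of the price. Matching buyers with sellers in fixed pairs shows that $G^{FB}\ge cn$. Since $G\le CV$, (c) implies (b). Since $\rho\le1/V$, (b) implies (a). In a symmetric equilibrium, $\rho\le1/(\alpha_0n)$.
\end{proof}

The model is invariant under the \emph{reflection} that exchanges buyers with sellers and maps $(x,\omega,v,b,k)$ to $(1-x,1-\omega,-v,-b,1-k)$. Every statement about buyers therefore has a counterpart for sellers.

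Fix a buyer $i$ and the strategies of the others. Let $\chi(b)$ indicate that she trades when she bids $b$, and let $P(b)$ be the resulting price. Define
\[
q_i(b)=\E\chi(b),\qquad \Pi_i(x,b)=\E\big[f(x|\omega)(v(x,\omega)-P(b))\chi(b)\big],\qquad u_i(x)=\sup_b\Pi_i(x,b).
\]
Thus $\Pi_i$ is her interim payoff multiplied by the density of her signal. Bidding $\min I$ shows that $u_i\ge0$.

Let $\mu_i$ be the law of $(x,b)$ when $x$ is uniform and $b$ follows her strategy. Given $\omega$, her actual pair has law $f(x|\omega)\,d\mu_i$. The probability that her pair lies in a set $E$ and she trades is therefore $\asymp\int_Eq_i\,d\mu_i$. In equilibrium, $\Pi_i(x,b)=u_i(x)$ for $\mu_i$-almost every pair.

Best responses need not be monotone in this model. The next lemma provides a substitute: a higher type can improve on any bid of a lower type by capping it at random.

\begin{lemma}\label{lem:cap}
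\begin{enumerate}
\item[(a)] For all $x\le x'$ and $b\in\B$,
\[
\Pi_i(x,b)+c(x'-x)q_i(b)\le Cu_i(x')+Chq_i(b).
\]
\item[(b)] In equilibrium, $u_i(x)\le C\pi_i$ for all $x$.
\item[(c)] In equilibrium, $1-x\le C(h+\pi_i/q_i(b))$ for $\mu_i$-almost every pair with $q_i(b)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix the other bids and all priorities. Both $\chi$ and $P$ are nondecreasing in $b$. If $\chi(b)=1$, then $P(b)\le b$, and $P(b)\ge b'$ for every $b'$ with $\chi(b')=0$.

For $\hat\omega\in[0,1]$, let $\hat b$ be the largest admissible bid not exceeding $\min\{b,v(x',\hat\omega)\}$. Then
\begin{equation}\label{eq:cap}
(v(x',\omega)-P(\hat b))\chi(\hat b)\ \ge\ \one\{\omega\le\hat\omega\}\,(v(x',\omega)-P(b))\chi(b)-h\chi(b).
\end{equation}
Indeed, if $\omega>\hat\omega$, the left side is nonnegative. If $\omega\le\hat\omega$ and $\chi(\hat b)=\chi(b)$, the cap can only lower the price. If $\omega\le\hat\omega$ and the cap loses the trade, then $P(b)\ge\hat b\ge v(x',\omega)-h$, so the right side is nonpositive.

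By MLRP, $f(x|\omega)/f(x'|\omega)=\nu([\omega,1])$ for a positive measure $\nu$ of total mass at most $C$. Multiply \eqref{eq:cap} by $f(x'|\omega)$, take expectations, and integrate over $\nu(d\hat\omega)$. This gives
\[
Cu_i(x')\ge\E\big[f(x|\omega)(v(x',\omega)-P(b))\chi(b)\big]-Chq_i(b),
\]
and (a) follows from $v_x\ge c$.

(b) We have $|\Pi_i|+|\partial_x\Pi_i|\le Cq_i(b)$, so $u_i$ is Lipschitz. Where it is differentiable, $u_i'(x)=\partial_x\Pi_i(x,b)$ for every optimal $b$. Hence
\[
\sup u_i\le\int_0^1(u_i+|u_i'|)\,dx\le C\int q_i\,d\mu_i\le C\pi_i.
\]

(c) Apply (a) with $x'=1$, and use (b) and $\Pi_i(x,b)\ge0$.
\end{proof}

\section{Markets without Insiders}\label{sec:conv}

We prove Theorem~\ref{thm:conv} in two parts. We first show that dispersed trade cannot remain small, and then that a market with much trade is competitive.

\subsection{Thin Markets}

\begin{proposition}\label{prop:thin}
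For every $\bar V$ there is $c>0$ such that every nontrivial equilibrium with $V\le\bar V$ and $h\le c$ has $\rho\ge c$.
\end{proposition}

The intuition is as follows. If all shares are small, a trader who trades with appreciable probability must have an extreme signal and earn almost nothing. Trades between extreme signals create a surplus, however, and someone must receive it. The only candidates are buyers (or sellers) who wait in a long queue at one price and are rarely served. We show that it pays to jump this queue.

We use the following single-crossing fact. Suppose that $\phi$ and $r$ are nondecreasing functions of $\omega$, that $r\ge r_0\ge0$, and that $W\ge0$ is a weight with $\E[\phi W]\ge0$. Then
\begin{equation}\label{eq:sc}
\E[\phi\,rW]\ge r_0\,\E[\phi W].
\end{equation}
This holds because $\phi(\omega)(r(\omega)-r(\omega_0))\ge0$ when $\omega_0$ is the point at which $\phi$ changes sign, or an endpoint if there is none.

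\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Assume to the contrary that there is a sequence of equilibria with $0<V\le\bar V$, $\rho\to0$ and $h\to0$. We pass to subsequences freely. All $o(\cdot)$ terms are uniform over states and traders. Note that $V$ may tend to zero.

\medskip\noindent\textbf{Step 1: Marked purchases.}
Call a pair $(x,b)$ of trader $i$ \emph{ordinary} if $q_i(b)\le L\pi_i$. By Lemma~\ref{lem:cap}, almost every other pair has $\Pi_i\le Cq_i(b)/L$, and its signal is within $C(h+1/L)$ of $1$ for a buyer and of $0$ for a seller.

Let $D$ be the expected number of traders who trade with an ordinary pair. Summing payoffs gives $G\le CV/L+CD$. Matching the trading buyers with the trading sellers gives $G\ge(c-C(h+1/L))V-CD$. These constants do not depend on $L$, so we can fix $L$ large enough that $D\ge cV$. By reflection we may assume that the expected number of ordinary purchases is at least $cV$.

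Ordinary purchases with $x>1-d$ number at most $CdLV$ in expectation. Fix $d$ small, and call an ordinary purchase with $x\le1-d$ \emph{marked}. The expected number of marked purchases is at least $cV$.

\medskip\noindent\textbf{Step 2: A price floor.}
Let $J=\rho^{-1/2}$. There are at least $1/\rho$ buyers. Hence there is $z\in\B$ such that, in expectation, at most $J$ buyers bid above $z$ and at least $J$ bid $z$ or more.

For $b\ge z$, let $S_b$ be the number of sellers who ask at most $b$. Let $A_b$ be the number of buyers who bid above $b$, and let $H_b=S_b-A_b$. Exactly $m-H_b$ traders bid above $b$. So exactly $H_b^+=\max\{H_b,0\}$ holders bid at most $b$. Given $\omega$, the counts $S_b$ and $A_b$ are independent sums of independent Bernoulli variables, and their conditional means are within constant factors of their unconditional means.

Consider a reference position in the ranking, with bid $z$ and priority $1-J^{-1/2}$. Let $K$ be the number of buyers above it, and $S'\le S_z$ the number of sellers below it. Then $\E K\ge J^{1/2}$ and $\E S'\ge(1-J^{-1/2})\E S_z$. At least $\min\{K,S'\}$ units are traded. By Chebyshev's inequality, $K\ge cJ^{1/2}$ with conditional probability $1-o(1)$. Therefore
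\[
\E\min\{S',cJ^{1/2}\}\le(1+o(1))V.
\]
This forces $\E S'$ to be bounded, so $\E S'^2\le C\,\E S'$. Using $\min\{S',M\}\ge S'-S'^2/M$, we obtain
\begin{equation}\label{eq:S}
\E S_z\le CV,\qquad \E S_z^2\le CV .
\end{equation}

Let $\mathcal E$ be the event that $S'\ne S_z$ or $K\le S_z+1$. By \eqref{eq:S} and the conditional independence of $K$ and $S_z$,
\begin{equation}\label{eq:bad}
\Pr(\mathcal E|\omega)=o(1),\qquad\E[S_z\one_{\mathcal E}]=o(V).
\end{equation}
Off $\mathcal E$, at least $m+2$ traders rank above the reference position. Then $P\ge z$, and every seller who asks at most $z$ sells. Moreover, a seller who deviates to $z$ sells at a price of at least $z$ with conditional probability $1-o(1)$. When $P<z$, at most $S_z$ units are traded. So the expected number of trades at prices below $z$ is $o(V)$.

Marked purchases at bids above $z$ number at most $CJL\rho V=o(V)$ in expectation. Hence those at bids of at most $z$ number at least $cV$, and
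\[
\E S_z\ge\E H_z^+\ge cV.
\]
By Cauchy--Schwarz and \eqref{eq:S}, $\Pr(H_z\ge1)\ge cV$. A buyer who bids above $z$ trades whenever $H_z\ge1$, so $q_i(b)\ge cV$ for all $b>z$. Together with Lemma~\ref{lem:cap}(c), this yields
\begin{equation}\label{eq:A}
\begin{gathered}
\Pr(b_i>z)\le C\rho\ \text{ for each buyer } i,\qquad \E A_z\le C,\qquad \Pr(A_z=0|\omega)\ge c,\\
\text{and every buyer who bids above $z$ has signal }1-o(1).
\end{gathered}
\end{equation}

Finally, a seller $j$ with signal $0$ could ask $z$, and $u_j(0)\le C\pi_j=o(1)$. Thus $\E[f(0|\omega)(z-v(0,\omega))]\le o(1)$. Writing $\phi(\omega)=v(1,\omega)-z$, we get
\begin{equation}\label{eq:floor}
\E[f(0|\omega)\phi(\omega)]\ge c .
\end{equation}
In particular, $z\le\max I-c$.

\medskip\noindent\textbf{Step 3: The deviation.}
Let $\delta=\rho+\sqrt h$. The number of admissible bids in $(z,z+\delta]$ is infinite or tends to infinity. If $\E S_{z+\delta}\to\infty$, let $b$ be the largest of them. Otherwise we may assume that $\E S_{z+\delta}\le C$. By \eqref{eq:A}, we can then choose $b$ among them so that the expected number of traders who bid exactly $b$ tends to zero.

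Let $\sigma=\min\{1,\E S_b\}$, so that $\sigma\ge cV$. Fix a buyer $i$, and let $w(\omega)\le C\sigma$ be the conditional probability that she trades if she bids $b$. We will show that
\begin{equation}\label{eq:goal}
\E[f(1|\omega)\phi(\omega)w(\omega)]\ge c\sigma .
\end{equation}
She pays at most $z+\delta$, so \eqref{eq:goal} gives $u_i(1)\ge c\sigma-C\delta\sigma\ge cV$. This contradicts the bound $u_i(1)\le C\rho V$ of Lemma~\ref{lem:cap}(b). There are two cases.

\medskip\noindent\textbf{Case A: $\E S_b\to\infty$ or $\E A_b\to0$.}
Let $\tilde w(\omega)\asymp\sigma$ be the conditional probability that some seller ranks below her. Then $w=(1-o(1))\tilde w$. Indeed, if $\E S_b\to\infty$, both tend to one by \eqref{eq:A}. Otherwise the probability that another buyer bids $b$ or more tends to zero.

Given her priority, seller $j$ ranks below her with probability $f(0|\omega)r_j(\omega)$, where $r_j$ is nondecreasing by MLRP. The expression $(1-\prod_j(1-tr_j))/t$ is nondecreasing in each $r_j$. It is nonincreasing in $t$, because its numerator is concave in $t$ and vanishes at zero. Since $f(0|\cdot)$ is decreasing, $\tilde w(\omega)/f(0|\omega)$ is nondecreasing. Now \eqref{eq:goal} follows from \eqref{eq:floor} and \eqref{eq:sc}, with $r=f(1|\omega)\tilde w/f(0|\omega)$.

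\medskip\noindent\textbf{Case B: $\E S_b\le C$ and $\E A_b\ge c$.}
A seller who asks at most $b$ sells whenever $A_b$ exceeds the number of other such sellers. By \eqref{eq:A}, $A_b$ is asymptotically Poisson given $\omega$, with mean at least $c$. So this event has probability at least $c$. By Lemma~\ref{lem:cap}(c), every seller who asks at most $b$ has signal $o(1)$.

Write $H_b^+=N_B+N_S$, where $N_B$ counts the buyers and $N_S$ the sellers among the holders who bid at most $b$. We show that both groups value their units above $z$ on average.

The buyers earn nonnegative payoffs, and trades at prices below $z$ number $o(V)$. So the expected sum of $v(x_i,\omega)-z$ over the $N_B$ buyers is at least $-o(V)$. Replacing each signal by $1$ adds at least $c$ for every marked purchase. Hence $\E[\phi N_B]\ge cV\ge c\,\E N_B$.

A seller $j$ with an ask in $(z,b]$ does not gain by asking $z$ instead. When he would have sold anyway, the change costs him at most $\delta$. When he would have kept his unit, it gains him at least $z-v(x_j,\omega)$, except on an event of conditional probability $o(1)$. Sellers who ask at most $z$ keep $o(V)$ units in expectation, by \eqref{eq:bad}. So the expected sum of $v(x_j,\omega)-z$ over the $N_S$ sellers is at least $-o(\sigma)$. Their signals are $o(1)$, so $\E[\phi N_S]\ge c\,\E N_S-o(\sigma)$.

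By \eqref{eq:A}, $\E H_b^+\ge\E[S_b\one\{A_b=0\}]\ge c\sigma$. Adding the two bounds therefore gives
\begin{equation}\label{eq:hold}
\E[\phi H_b^+]\ge c\sigma .
\end{equation}

Next, $H_b+n-m$ is the number of traders who bid at most $b$. The sellers who do so have signals near $0$, and the buyers who do not have signals near $1$. Given $\omega$, this number is thus a sum of independent Bernoulli variables whose success probabilities are nonincreasing in $\omega$. Such sums have log-concave mass functions, so lowering one success probability lowers the sum in the likelihood ratio order. It follows that $\E[H_b\,|\,H_b\ge1,\omega]$ is nonincreasing in $\omega$. It is also at most $\E[S_b|\omega]/\Pr(S_b\ge1,A_b=0|\omega)\le C$. Applying \eqref{eq:sc} to \eqref{eq:hold} with $r=f(1|\omega)/\E[H_b\,|\,H_b\ge1,\omega]$ gives
\[
\E\big[f(1|\omega)\phi(\omega)\Pr(H_b\ge1|\omega)\big]\ge c\sigma .
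\]

To obtain \eqref{eq:goal}, it remains to show that $w(\omega)=\vartheta\Pr(H_b\ge1|\omega)+o(\sigma)$ for some $\vartheta\in[\frac12,1]$ that does not depend on $\omega$. If $\sigma\ge c$, take $\vartheta=1$, because ties at $b$ and the event $b_i>b$ have vanishing probability. If $\sigma\to0$, two or more sellers ask at most $b$ only with probability $o(\sigma)$. These sellers have signals $o(1)$. So, up to $o(\sigma)$,
\begin{align*}
\Pr(H_b\ge1|\omega)&=\Pr(A_b=0|\omega)f(0|\omega)\textstyle\sum_j\mu_j(b_j\le b),\\
w(\omega)&=\Pr(A_b=0|\omega)f(0|\omega)\textstyle\sum_j\big[\mu_j(b_j<b)+\frac12\mu_j(b_j=b)\big],
\end{align*}
where $j$ runs over the sellers. Take $\vartheta$ to be the ratio of the second sum to the first.
\end{proof}

\subsection{Thick Markets}

Let $G^*=\E[v(x,\omega)(\one\{x>x^*(\omega)\}-\alpha)]$ be the gains per trader in the limit economy. Since $v_x\ge c$, we have $G^*\ge c$. In any allocation, the holders' values sum to at most $mp^*+\sum_i(v(x_i,\omega)-p^*)^+$. Taking expectations and subtracting the sellers' values shows that $G^{FB}\le nG^*$.

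\begin{proposition}\label{prop:thick}
If $\alpha\in[\alpha_0,1-\alpha_0]$ and $h\le c$, every nontrivial equilibrium satisfies
\[
G^*-G/n+c\,\E(P-p^*(\omega))^2\le C(V^{-1/2}+h).
\]
\end{proposition}

\begin{proof}
The left side is bounded, so we may assume that $V$ is large. Let $T=\sum_i\min\{\pi_i,1-\pi_i\}$.

\medskip\noindent\textbf{Step 1: $T\ge cV$.}
Fix $d$ with $\Pr(x_i>1-2d)\le\frac14$. A buyer with $\pi_i\ge\frac12$ has an optimal pair with $x\le1-2d$ and $q_i(b)\ge c$. For small $h$, Lemma~\ref{lem:cap}(a) gives $u_i\ge c$ on $[1-d,1]$, so her expected payoff is at least $c$. The same holds for sellers. Thus at most $CG$ traders have $\pi_i\ge\frac12$.

Let $\bar v(\omega)=\E[v(x,\omega)|\omega]$. Equal numbers of buyers and sellers trade, so $G$ is a signed sum of the terms $\E[(v(x_i,\omega)-\bar v(\omega))\one\{i\text{ trades}\}]$. Since $v(x_i,\omega)-\bar v(\omega)$ has mean zero, each term is at most $C\min\{\pi_i,1-\pi_i\}$ in absolute value. Hence $G\le CT$, and $2V=\sum_i\pi_i\le T+CG\le CT$.

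\medskip\noindent\textbf{Step 2: Price impact.}
Fix $t\in I$, and let $N$ be the number of bids above $t$. Let $\mathcal H=\{i:\Pr(b_i>t)>\frac12\}$. Let $D$ count the members of $\mathcal H$ who bid at most $t$ and the nonmembers who bid above $t$. For every $\omega$ we have $\mathrm{Var}(N|\omega)\ge c\,\E D$ and $\E[D|\omega]\le C_1\E D$, with a constant $C_1\ge1$.

Suppose first that $\E D\ge T/(8C_1)$. A sum of independent Bernoulli variables with variance $s^2$ has atoms of size at most $C/s$, because its characteristic function at $y$ has modulus at most $\exp(-s^2(1-\cos y))$. So $\Pr(|N-m|\le1)\le CT^{-1/2}$.

Suppose instead that $\E D<T/(8C_1)$. The set of holders differs from $\mathcal H$ in at most $D+|N-m|\le2D+|m-|\mathcal H||$ traders, and in expectation it differs in at least $T$. Hence $|m-|\mathcal H||\ge3T/4$. The event $|N-m|\le1$ then requires $D\ge T/2$, which has probability at most $C/T$ by Chebyshev's inequality.

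Let $\Gamma=b_{(m-1)}-b_{(m+2)}$. Integrating over $t$ gives $\E\Gamma\le CV^{-1/2}$.

\medskip\noindent\textbf{Step 3: A common deviation.}
By MLRP, $x^*$ has derivative at least $c$ and takes values in $[c,1-c]$. Let $\hat\omega(x)$ be its inverse, extended by the constants $0$ and $1$. Define $\beta(x)=v(x,\hat\omega(x))$. Then $\beta$ has slopes in $[c,C]$, and $\beta(x^*(\omega))=p^*(\omega)$.

Let a trader deviate to $\beta$, rounded to the nearest admissible bid. To compute the payoff, we may replace the deviator's signal by a copy $x$ that is independent of the equilibrium bids given $\omega$. Given $\omega$ and those bids, $\beta(x)$ lies in $[b_{(m+2)}-h,\,b_{(m-1)}+h]$ with probability at most $C(\Gamma+h)$. Outside this interval, the deviator is a holder exactly when $\beta(x)>P$, and any trade of hers takes place within $\Gamma$ of $P$. No trader gains from the deviation. Summing over the $(1-\alpha)n$ buyers and $\alpha n$ sellers, we get
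\[
G/n\ge\E\big[(v(x,\omega)-P)(\one\{\beta(x)>P\}-\alpha)\big]-C(\E\Gamma+h).
\]
Given $\omega$ and $P$, the event $x>x^*(\omega)$ has probability $\alpha$. So the expectation on the right equals
\[
G^*+\E\big[(v(x,\omega)-P)\big(\one\{\beta(x)>P\}-\one\{x>x^*(\omega)\}\big)\big].
\]
If $P<p^*$, the difference of indicators equals $1$ on $\{x\le x^*,\ \beta(x)>P\}$ and $0$ elsewhere. On this set $v(x,\omega)\ge\beta(x)$. If $P\ge p^*$, it equals $-1$ on $\{x>x^*,\ \beta(x)\le P\}$ and $0$ elsewhere. On this set $v(x,\omega)\le\beta(x)$. In both cases the integrand is at least $|\beta(x)-P|$ on the set in question. As $\beta$ is Lipschitz and $x^*\in[c,1-c]$, the integral over $x$ is at least $c(P-p^*)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
By Proposition~\ref{prop:thick}, there is $\bar V$ such that $G\ge nG^*/2$ whenever $V>\bar V$ and $h$ is small. By Proposition~\ref{prop:thin}, $V>\bar V$ whenever $\rho$ and $h$ are small. Since $G\le CV$, we get $V\ge cn$. Substituting this into Proposition~\ref{prop:thick}, and using $G^{FB}\le nG^*$, completes the proof.
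\end{proof}

\section{The Insider Effect}\label{sec:ins}

With private values and continuous bids, the condition on market shares is redundant, by the theorem of \citet{CS}. We now show that it is not redundant in general.

\begin{theorem}\label{thm:ins}
Let $k\in(0,1)$ and $h=0$. Fix $g$, a signal density $f^\circ$ as in Section~\ref{sec:model}, and a $C^2$ common value $v^\circ(\omega)$ with positive derivative. Every uniform neighborhood of $(f^\circ,v^\circ)$ contains a nonempty $C^2$-open set of environments, each of which has the following property.

There are four nondecreasing bidding functions such that, for all $m\ge2$ and $n-m\ge2$, it is a nontrivial equilibrium for two buyers and two sellers to use them, while all other buyers bid $v(0,0)$ and all other sellers ask $v(1,1)$. These other traders never trade. Any bid that would give one of them a positive probability of trade yields a strictly negative payoff, whatever the signal.
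\end{theorem}

In these equilibria, $G$ and the joint law of the state and the transaction price do not depend on the market size. Hence $G/G^{FB}=O(1/n)$ when $\alpha\in[\alpha_0,1-\alpha_0]$, and prices do not aggregate information.

To see the idea, call the four traders \emph{insiders} and the rest \emph{outsiders}. Insiders are active only when their signals are within order $\varepsilon$ of an extreme. If such signals are nearly equally informative, competition between the two insiders on each side leaves them a very small rent. An outsider faces one more rival than an insider does. If she bids low, she loses the trades in which that rival is optimistic. If she bids high, the rival raises her price. Either loss exceeds the rent.

\subsection{Best Response Analysis}

We first describe the environments. Choose a smooth nondecreasing map $\varphi_0$ of $[0,1]$, uniformly close to the identity, that equals $0$ on $[0,d_0]$ and $1$ on $[1-d_0,1]$ for some $d_0>0$. For $\kappa\ge0$ let
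\[
\varphi_\kappa(x)=(1-\kappa)\varphi_0(x)+\kappa x,\qquad
f_\kappa(x|\omega)=\frac{f^\circ(\varphi_\kappa(x)|\omega)}{\int_0^1f^\circ(\varphi_\kappa(y)|\omega)\,dy}.
\]
The pair $e_0=(f_0,v^\circ)$ is our reference point, although it is not itself an environment. By MLRP, $a(\omega)=f_0(1|\omega)$ is strictly increasing and $\theta(\omega)=f_0(0|\omega)$ is strictly decreasing.

There is $K_0$ such that, for $\lambda\in(0,1]$ and small $\kappa>0$, the environment $(f_\kappa,v^\circ+\kappa\lambda x)$ satisfies
\begin{equation}\label{eq:open}
\frac{\kappa}{K_0}<\partial_x\partial_\omega\log f<K_0\kappa\ \text{ for }x\in[0,d_0]\cup[1-d_0,1],\qquad\frac{\kappa\lambda}2<v_x<2\kappa\lambda .
\end{equation}
These conditions are open, and this environment tends to $e_0$ in $C^2$ as $\kappa\to0$. It therefore suffices to find a $C^2$-neighborhood $\mathcal N$ of $e_0$ and a number $\lambda$ such that, for all small $\kappa$, every environment in $\mathcal N$ that satisfies \eqref{eq:open} has the stated property. In this section, $c$ and $C$ depend only on $g$, $e_0$, $k$ and $K_0$.

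Next we describe the strategies. Given $\varepsilon>0$, a number $t_0$, and positive continuous functions $\xi,\eta$ on $[0,1]$, define for $\tau\in[0,1]$
\[
t_\tau=t_0+\varepsilon\tau,\qquad x_\tau=1-\varepsilon\int_\tau^1\xi,\qquad y_\tau=\varepsilon\int_0^\tau\eta .
\]
An insider buyer with signal $x_\tau$ bids $t_\tau$, and an insider seller with signal $y_\tau$ asks $t_\tau$. We call these types \emph{active}. All other types bid as the outsiders do. We will have $v(0,0)<t_0<t_1<v(1,1)$, so only active types trade.

Write $\avg{\cdot}$ for the integral against $g(\omega)\,d\omega$, and set
\begin{gather*}
r=1-F(x_\tau|\omega),\qquad s=F(y_\tau|\omega),\qquad f^+=f(x_\tau|\omega),\qquad f^-=f(y_\tau|\omega),\\
Q=(1-r)(1-s)+rs,\qquad \tilde Q=(1-r)(1-s)+rs/2 .
\end{gather*}
Consider an insider buyer, and let $Z\le Z^+$ be the $m$-th and $(m-1)$-th highest of the other bids. With a bid $b>Z$ she trades and pays $Z+k(\min\{b,Z^+\}-Z)$. Let $H$ be the number of sellers who ask at most $t_\tau$, minus the number of other buyers who bid above $t_\tau$. Then
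\begin{align*}
\Pr(Z\le t_\tau|\omega)&=\Pr(H\ge1|\omega)=2s(1-s)(1-r)+s^2,\\
\Pr(Z\le t_\tau<Z^+|\omega)&=\Pr(H=1|\omega)=2s\tilde Q .
\end{align*}
The derivative of the first line with respect to the bid is $2w_B$, where $w_B=Qf^-\eta+s(1-s)f^+\xi$. Her payoff is therefore
\begin{equation}\label{eq:pay}
\Pi(x,t_\tau)=2\varepsilon\int_0^\tau M_B(x,\tau')\,d\tau',
\end{equation}
where
\[
M_B(x,\tau)=\avg{f(x|\omega)\,w_B\,\psi_B(x)},\qquad\psi_B(x)=v(x,\omega)-t_\tau-ks\tilde Q/w_B .
\]

For the moment, we add an artificial constant $\Delta$ to the sellers' values. By reflection, an insider seller with signal $y$ who asks $t_\tau$ earns $2\varepsilon\int_\tau^1M_S(y,\tau')\,d\tau'$, where
\begin{gather*}
M_S(y,\tau)=\avg{f(y|\omega)\,w_S\,\psi_S(y)},\qquad w_S=Qf^+\xi+r(1-r)f^-\eta,\\
\psi_S(y)=t_\tau-v(y,\omega)-\Delta-(1-k)r\tilde Q/w_S .
\end{gather*}
None of these expressions depends on $n$ or $m$. Finally, define
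\[
t^*=\frac{\avg{a\theta v^\circ}}{\avg{a\theta}},\qquad
\gamma_B=\frac{\avg{a^2\theta(v^\circ-t^*)}}{\avg{a\theta}},\qquad
\gamma_S=\frac{\avg{a\theta^2(t^*-v^\circ)}}{\avg{a\theta}} .
\]
Both $\gamma_B$ and $\gamma_S$ are covariances of strictly increasing functions, so they are positive.

\begin{lemma}\label{lem:foc}
There are $\varepsilon_0>0$ and a $C^2$-neighborhood $\mathcal N$ of $e_0$ with the following property. For all $\varepsilon\in(0,\varepsilon_0]$ and $(f,v)\in\mathcal N$, there are $(\xi,\eta,t_0,\Delta)$, continuous in $(\varepsilon,f,v)$, such that
\[
M_B(x_\tau,\tau)=M_S(y_\tau,\tau)=0\qquad\text{for all }\tau\in[0,1].
\]
As $(\varepsilon,f,v)\to(0,e_0)$, they converge uniformly to $(k/\gamma_B,\ (1-k)/\gamma_S,\ t^*,\ 0)$.
\end{lemma}

\begin{proof}
The equations are singular at the endpoints, so we first rewrite them. Regard $r,s,f^\pm,Q$ as functions of a point $(x,y)$ in place of $(x_\tau,y_\tau)$, and define
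\[
D=\avg{f^+f^-Q},\qquad v^B=\avg{f^+f^-Q\,v(x,\omega)}/D,\qquad v^S=\avg{f^+f^-Q\,v(y,\omega)}/D .
\]
Let $\hat r=r/(1-x)$ and $\hat s=s/y$. These are averages of $f$, so they extend smoothly to $(1,0)$. Set
\[
t_0=v^B(x_0,y_0),\qquad\Delta=t_1-v^S(x_1,y_1).
\]
Define bounded operators on $C[0,1]$ by
\[
\Lop p(\tau)=\frac1\tau\int_0^\tau p,\qquad\Rop p(\tau)=\frac1{1-\tau}\int_\tau^1p.
\]
Evaluating along the path $(x_\tau,y_\tau)$, we have
\begin{align*}
v^B-t_\tau&=\varepsilon\tau\,\Lop[\xi v^B_x+\eta v^B_y-1],& y_\tau&=\varepsilon\tau\,\Lop\eta,\\
t_\tau-v^S-\Delta&=\varepsilon(1-\tau)\,\Rop[\xi v^S_x+\eta v^S_y-1],& 1-x_\tau&=\varepsilon(1-\tau)\,\Rop\xi .
\end{align*}
Hence $M_B(x_\tau,\tau)=\varepsilon\tau\Phi_B$ and $M_S(y_\tau,\tau)=\varepsilon(1-\tau)\Phi_S$, where
\begin{align*}
\Phi_B={}&\eta D\,\Lop[\xi v^B_x+\eta v^B_y-1]\\
&+(\Lop\eta)\avg{f^+\hat s\,\big\{(v(x_\tau,\omega)-t_\tau)(1-s)f^+\xi-k\tilde Q\big\}},\\
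\Phi_S={}&\xi D\,\Rop[\xi v^S_x+\eta v^S_y-1]\\
&+(\Rop\xi)\avg{f^-\hat r\,\big\{(t_\tau-v(y_\tau,\omega)-\Delta)(1-r)f^-\eta-(1-k)\tilde Q\big\}} .
\end{align*}
The map $(\xi,\eta)\mapsto(\Phi_B,\Phi_S)$ takes an open subset of $C[0,1]^2$ into $C[0,1]^2$, and it is defined for $\varepsilon=0$ as well. Since $f$ and $v$ are $C^2$, it is Fr\'echet differentiable. The map and its derivative are jointly continuous in $(\xi,\eta,\varepsilon,f,v)$.

At $\varepsilon=0$ and $(f,v)=e_0$, the path is the single point $(1,0)$. There $Q_x=a$ and $Q_y=-\theta$. Thus $t_0=t^*$, $\Delta=0$, $v^B_x=v^S_x=\gamma_B$ and $v^B_y=v^S_y=\gamma_S$. After division by $\avg{a\theta}$, the equations read
\begin{align*}
\eta\,\Lop[\gamma_B\xi+\gamma_S\eta-1]+(\Lop\eta)(\gamma_B\xi-k)&=0,\\
\xi\,\Rop[\gamma_B\xi+\gamma_S\eta-1]+(\Rop\xi)(\gamma_S\eta-(1-k))&=0 .
\end{align*}
They are solved by the constants $\xi=k/\gamma_B$ and $\eta=(1-k)/\gamma_S$. Up to positive factors, the derivative at this solution is
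\[
(\dot\xi,\dot\eta)\mapsto(\Lop p+\gamma_B\dot\xi,\ \Rop p+\gamma_S\dot\eta),\qquad p=\gamma_B\dot\xi+\gamma_S\dot\eta .
\]
Adding the two components shows that it is invertible if $p+\Lop p+\Rop p=j$ has a unique solution $p\in C[0,1]$ for each $j\in C[0,1]$.

Put $\Psi(\tau)=\int_0^\tau p$ and $\ell=\Psi(1)$. After multiplication by $\tau(1-\tau)$, the equation becomes
\[
\big(\tau(1-\tau)\Psi\big)'=\tau(1-\tau)j-\tau\ell .
\]
This forces
\[
\ell=2\int_0^1z(1-z)j(z)\,dz,\qquad
\Psi(\tau)=\frac{1}{\tau(1-\tau)}\int_0^\tau z\big((1-z)j(z)-\ell\big)\,dz,
\]
which proves uniqueness. Conversely, define $\ell$ and $\Psi$ by these formulas. Then $\Psi(\tau)/\tau$ extends continuously to $0$, and
\[
\frac{\ell-\Psi(\tau)}{1-\tau}=\frac1{\tau(1-\tau)^2}\int_\tau^1(1-z)\big(zj(z)-\ell\big)\,dz
\]
extends continuously to $1$. So $p=j-\Psi/\tau-(\ell-\Psi)/(1-\tau)$ is continuous, equals $\Psi'$, and solves the equation. The lemma follows from the implicit function theorem in Banach spaces, with $(\varepsilon,f,v)$ as a continuous parameter.
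\end{proof}

We shrink $\varepsilon_0\le1$ and $\mathcal N$ as needed below, independently of $\kappa$ and $\lambda$. In particular, we assume that $\xi,\eta,w_B,w_S\asymp1$ and $v_\omega\ge c$. We also assume that active signals lie within $\min\{d_0,\frac14\}$ of the extremes, and that each insider is inactive with conditional probability at least $\frac12$.

\begin{lemma}\label{lem:glob}
Let an environment in $\mathcal N$ satisfy \eqref{eq:open}. Then $M_B(x,\tau)$ has the sign of $x-x_\tau$ for all $x\in[0,1]$, and $M_B(x,\tau)\asymp\kappa(x-x_\tau)$ for $x\ge x_\tau$. The reflected statements hold for $M_S$.
\end{lemma}

\begin{proof}
The term $ks\tilde Q/w_B$ has $\omega$-derivative $O(\varepsilon)$, so $\partial_\omega\psi_B\asymp1$. Let $\Lambda(\omega)=f(x|\omega)/f^+$. Then
\[
M_B(x,\tau)=\avg{f(x|\omega)w_B\,(v(x,\omega)-v(x_\tau,\omega))}+\avg{f^+w_B\,\psi_B(x_\tau)\,\Lambda}.
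\]
The first term has the sign of $x-x_\tau$. By Lemma~\ref{lem:foc}, $\psi_B(x_\tau)$ has mean zero under the weight $gf^+w_B\asymp1$. So the second term is, up to a factor $\asymp1$, the covariance of $\psi_B(x_\tau)$ and $\Lambda$. By MLRP it has the sign of $x-x_\tau$ as well.

Now let $x\ge x_\tau$. By \eqref{eq:open}, the first term is at most $C\kappa(x-x_\tau)$, and $\Lambda'\asymp\kappa(x-x_\tau)$. The covariance is therefore $\asymp\kappa(x-x_\tau)$.
\end{proof}

\subsection{Equilibrium Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:ins}]
Fix an environment in $\mathcal N$ that satisfies \eqref{eq:open}.

\medskip\noindent\textbf{Step 1: Removing $\Delta$.}
By \eqref{eq:pay} and Lemma~\ref{lem:glob}, an insider buyer with signal $x_\tau$ earns $\Pi(x_\tau,t_\tau)\asymp\kappa\varepsilon^2\tau^2$. Her expected payoff is thus $\asymp\kappa\varepsilon^3$, and the same holds for the sellers. The expected volume satisfies $V\asymp\varepsilon^2$.

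The four payoffs sum to the gains from trade. With the sellers' values shifted, these gains equal $V(\bar\delta-\Delta)$, where $\bar\delta$ is the average of $v(x,\omega)-v(y,\omega)$ over trades between a buyer $x$ and a seller $y$. By \eqref{eq:open}, $\bar\delta\in[\kappa\lambda/4,2\kappa\lambda]$. Hence
\[
\kappa(\lambda/4-C\varepsilon)\le\Delta\le\kappa(2\lambda-c\varepsilon).
\]
For a large constant $K_1$, we get $\Delta>0$ at $\varepsilon=\lambda/K_1$ and $\Delta<0$ at $\varepsilon=K_1\lambda$. Set $\lambda=\varepsilon_0/K_1$. By continuity, $\Delta=0$ for some $\varepsilon\in[\varepsilon_0/K_1^2,\varepsilon_0]$. We fix this $\varepsilon$, and note that its lower bound does not depend on $\kappa$.

\medskip\noindent\textbf{Step 2: Insiders.}
For any buyer, insider or outsider, a bid of at most $t_0$ almost surely does not trade. A bid above $t_1$ is no better than $t_1$, because it weakly raises her price and adds only trades at prices of at least $v(1,1)$.

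Within $[t_0,t_1]$, Lemma~\ref{lem:glob} shows that the payoff of an insider with signal $x_\tau$ increases up to $t_\tau$ and decreases afterwards. For signals below $x_0$ it decreases from zero. The insider buyers therefore play best responses, and by reflection so do the insider sellers.

\medskip\noindent\textbf{Step 3: Outsiders.}
Consider an outsider buyer with signal $1$ who bids $t_\tau$, where $\tau\in(0,1]$. She faces the opponents of insider buyer~1, and in addition buyer~1 herself. Without buyer~1, her payoff would be $\Pi(1,t_\tau)\le C\kappa\varepsilon^2\tau$, by \eqref{eq:pay} and Lemma~\ref{lem:glob}. Let $H$ be as before, computed without buyer~1. We bound the loss that buyer~1 causes.

Suppose that buyer~1 bids above $t_\tau$. If $H\ge2$, the outsider still trades, at a weakly higher price. If $H=1$, she loses a trade whose price was at most $t_\tau$. The loss from this case is at least
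\[
\avg{f(1|\omega)(v(1,\omega)-t_\tau)\,2rs\tilde Q}
=2(1-x_\tau)\,y_\tau\avg{f(1|\omega)(v(1,\omega)-t_\tau)\,\hat r\hat s\tilde Q}.
\]
The last bracket tends to $\avg{a\theta}\gamma_B>0$ as $(\varepsilon,f,v)\to(0,e_0)$. So this loss is at least $c\varepsilon^2\tau(1-\tau)$.

Suppose instead that buyer~1 bids below $t_\tau$. The outsider then trades in the same events as before, at a weakly higher price. Consider the event that buyer~1 bids in $[t_{2\tau/3},t_\tau)$, seller~1 asks at most $t_{\tau/3}$, and the other two insiders are inactive. It has conditional probability at least $c\varepsilon^2\tau^2$, and on it the price rises by at least $(1-k)\varepsilon\tau/3$. The loss from this case is at least $c\varepsilon^3\tau^3$.

Since $(1-\tau)+\tau^2\ge\frac34$, the outsider's payoff is at most
\[
\varepsilon^2\tau\big(C\kappa-c(1-\tau)-c\varepsilon\tau^2\big)\le\varepsilon^2\tau\big(C\kappa-\tfrac34c\varepsilon\big).
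\]
By Step~1, this is negative for all small $\kappa$. Together with Step~2, it shows that every bid that trades with positive probability loses money at signal $1$. Thus $u_i(1)=0$. Lemma~\ref{lem:cap}(a), with $x'=1$ and $h=0$, extends the strict loss to every lower signal. Outsider sellers are treated by reflection, which uses $k>0$ in place of $k<1$.
\end{proof}

\section{An Example of the Insider Effect}\label{sec:ex}

Let the state be uniform, let $k=\frac12$, and take $\varphi_0$ with $\varphi_0(1-x)=1-\varphi_0(x)$. Consider
\[
f(x|\omega)=1+(2\omega-1)\big(\varphi_\kappa(x)-\tfrac12\big),\qquad v(x,\omega)=\omega+\kappa\lambda x .
\]
Here $a=\frac12+\omega$ and $\theta=\frac32-\omega$. Direct integration gives $\avg{a\theta}=\frac{11}{12}$, $t^*=\frac12$ and $\gamma_B=\gamma_S=\frac{17}{220}$.

For small $\lambda$ and then small $\kappa$, the proof of Theorem~\ref{thm:ins} applies. The insiders trade at prices near $\frac12$, and their active bids rise with their signals at a slope near $\gamma_B/k=\frac{17}{110}$. At most two units change hands, whatever the number of traders. In the same environment, by Theorem~\ref{thm:conv}, every nontrivial symmetric equilibrium of a large balanced market has a volume of order $n$ and a price near $p^*(\omega)$.

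\section{Conclusion}\label{sec:conc}

We asked whether any amount of trade is enough to make a large double auction competitive when values are interdependent. We found that (1) it is enough whenever no trader has a substantial market share, and in particular in every symmetric equilibrium; and (2) it is not enough in general, because a few insiders can expose every entrant to adverse selection. The largest market share separates the two outcomes exactly.

\subsection{Technical Choices and Limitations}

Theorem~\ref{thm:conv} is not an existence result. We allow price grids because the existence theorems of \citet{RP} and \citet{BG} are stated for grids. We made no attempt to optimize the rate of convergence. The proofs use conditionally independent signals with bounded likelihood ratios, unit demand, and a bounded set of bids.

Theorem~\ref{thm:ins} requires continuous bids and $0<k<1$. We do not know whether insider equilibria can occur in arbitrarily large markets when $k\in\{0,1\}$. Its environments have a small private component and extreme signals that are nearly equally informative. Some restriction is necessary, since the effect is absent under private values. As in \citet{CS}, we impose no equilibrium refinement beyond nontriviality.

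\subsection*{Implications for Market Design}

Admitting more participants need not revive a thin market. In the equilibria of Theorem~\ref{thm:ins}, the outsiders have the same preferences and the same quality of information as the insiders, and any number of them can be added without effect.

Concentration is a better diagnostic than the number of participants. Within the model, an operator who sees that trade occurs, and that no participant accounts for much of it, can conclude that the market is close to competitive. This conclusion requires no knowledge of the strategies being played.

\begin{thebibliography}{99}
\bibitem[Barelli and Govindan(2024)]{BG} P.~Barelli and S.~Govindan. Existence of monotone equilibria in large double auctions. \emph{Theoretical Economics}, 19:565--582, 2024.
\bibitem[Barelli et~al.(2024)]{BGW} P.~Barelli, S.~Govindan, and R.~Wilson. Strategic foundations of efficient rational expectations. \emph{Review of Economic Studies}, 2024.
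\bibitem[Chatterjee and Samuelson(1983)]{ChS} K.~Chatterjee and W.~Samuelson. Bargaining under incomplete information. \emph{Operations Research}, 31:835--851, 1983.
\bibitem[Cripps and Swinkels(2006)]{CS} M.~W. Cripps and J.~M. Swinkels. Efficiency of large double auctions. \emph{Econometrica}, 74:47--92, 2006.
\bibitem[Feldman et~al.(2016)]{FILRS} M.~Feldman, N.~Immorlica, B.~Lucier, T.~Roughgarden, and V.~Syrgkanis. The price of anarchy in large games. In \emph{Proceedings of STOC}, 2016.
\bibitem[Fudenberg et~al.(2007)]{FMS} D.~Fudenberg, M.~Mobius, and A.~Szeidl. Existence of equilibrium in large double auctions. \emph{Journal of Economic Theory}, 133:550--567, 2007.
\bibitem[Jackson and Swinkels(2005)]{JS} M.~O. Jackson and J.~M. Swinkels. Existence of equilibrium in single and double private value auctions. \emph{Econometrica}, 73:93--139, 2005.
\bibitem[Karlin and Rubin(1956)]{KR} S.~Karlin and H.~Rubin. The theory of decision procedures for distributions with monotone likelihood ratio. \emph{Annals of Mathematical Statistics}, 27:272--299, 1956.
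\bibitem[Kojima and Yamashita(2017)]{KY} F.~Kojima and T.~Yamashita. Double auction with interdependent values: Incentives and efficiency. \emph{Theoretical Economics}, 12:1393--1438, 2017.
\bibitem[Lehmann(1988)]{Leh} E.~L. Lehmann. Comparing location experiments. \emph{Annals of Statistics}, 16:521--533, 1988.
\bibitem[Milgrom(1981)]{Mil} P.~R. Milgrom. Rational expectations, information acquisition, and competitive bidding. \emph{Econometrica}, 49:921--943, 1981.
\bibitem[Pesendorfer and Swinkels(1997)]{PS} W.~Pesendorfer and J.~M. Swinkels. The loser's curse and information aggregation in common value auctions. \emph{Econometrica}, 65:1247--1281, 1997.
\bibitem[Reny and Perry(2006)]{RP} P.~J. Reny and M.~Perry. Toward a strategic foundation for rational expectations equilibrium. \emph{Econometrica}, 74:1231--1269, 2006.
\bibitem[Rustichini et~al.(1994)]{RSW} A.~Rustichini, M.~A. Satterthwaite, and S.~R. Williams. Convergence to efficiency in a simple market with incomplete information. \emph{Econometrica}, 62:1041--1063, 1994.
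\bibitem[Satterthwaite and Williams(1989)]{SW} M.~A. Satterthwaite and S.~R. Williams. Bilateral trade with the sealed bid $k$-double auction: Existence and efficiency. \emph{Journal of Economic Theory}, 48:107--133, 1989.
\bibitem[Satterthwaite et~al.(2015)]{SWZ} M.~A. Satterthwaite, S.~R. Williams, and K.~E. Zachariadis. Price discovery using a double auction. Working paper, 2015. A revised version appeared in \emph{Games and Economic Behavior}, 131:57--83, 2022.
\end{thebibliography}
\end{document}
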